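\documentclass[11pt]{article}
\usepackage{a4wide,amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corol}[theorem]{Corollary}
\newcommand{\heading}[1]{\vspace{1ex}\par\noindent{\bf\boldmath #1}}
\newcommand{\proofend}{\hfill$\Box$\par\smallskip}

\title{Higher-order contact and lower envelopes of polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The lower envelope of $n$ polynomials of degree $s$, or of $n$ segments of
polynomials of degree $s-2$, has at most $\lambda_s(n)$ pieces, where
$\lambda_s(n)$ is the maximum length of a Davenport--Schinzel sequence of
order~$s$. In 1988 Wiernik and Sharir proved that line segments attain this
bound up to a constant factor. It has been an open problem whether their
theorem extends to all degrees.

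We show that it does not. For every fixed $t\ge2$, the lower envelope of $n$
polynomials of degree at most $2t+2$, or of $n$ polynomial segments of degree
at most $2t+1$, has at most
\[
n\cdot 2^{O(\alpha(n)^{t-1}+\alpha(n)\log\alpha(n))}
\]
pieces, where $\alpha$ is the inverse Ackermann function. The corresponding
Davenport--Schinzel bounds are $n\cdot2^{\Theta(\alpha(n)^t)}$.

The proof rests on a \emph{transitivity} property of high-order contact between
polynomials, analogous to the transitivity of higher-order monotonicity
found by Eli\'a\v{s} and Matou\v{s}ek.
\end{abstract}

\section{Introduction}

We consider families of $n$ real functions of one variable, which we call
\emph{curves}. Either all curves are polynomials on the whole line, or all are
\emph{polynomial segments}, i.e., polynomials restricted to closed intervals.
A curve is \emph{visible} at $x$ if it is defined at $x$ and is strictly
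smaller there than every other curve defined at~$x$.

The \emph{complexity} of the lower envelope is the largest $N$ for which there
are points $x_1<\cdots<x_N$ such that some curve is visible at each $x_i$ and
consecutive points have different visible curves. In general position, this is
the number of pieces of the pointwise minimum. Degrees are fixed throughout,
and implicit constants may depend on them.

\heading{Davenport--Schinzel sequences. }
A sequence with no two equal adjacent terms is a \emph{Davenport--Schinzel
sequence of order $s$} if it has no subsequence $abab\ldots$ of length $s+2$
with $a\ne b$. Let $\lambda_s(n)$ be the maximum length of such a sequence on
$n$ letters. Two polynomials of degree at most $s$ cross at most $s$ times, so
their visible curves form a sequence of order~$s$ \cite{DS}. Segments of degree
at most $s-2$ also give order $s$, since endpoints can add two alternations.

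Hart and Sharir \cite{HS} proved that $\lambda_3(n)=\Theta(n\alpha(n))$. For
higher orders, the following is known.

\begin{theorem}[Agarwal, Sharir, and Shor \cite{ASS}; Nivasch \cite{Niv};
Pettie \cite{Pet}]\label{t:ds}
For every fixed $t\ge2$ and $s\in\{2t+2,2t+3\}$,
\[
\lambda_s(n)=n\cdot 2^{(1+o(1))\alpha(n)^t/t!}.
\]
\end{theorem}

\heading{The realizability problem. }
The bound $\lambda_s(n)$ cannot be improved for arbitrary continuous functions
that cross pairwise at most $s$ times. The functions arising in applications,
however, are algebraic. In the first nontrivial case this makes no difference.

\begin{theorem}[Wiernik and Sharir \cite{WS}]\label{t:ws}
The maximum complexity of the lower envelope of $n$ line segments is
$\Theta(\lambda_3(n))$.
\end{theorem}

Agarwal and Sharir \cite{AS} asked for natural geometric realizations of
sequences of higher order. Pettie \cite[Section~8]{Pet} lists as an open
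problem whether Theorem~\ref{t:ws} generalizes to polynomials, or polynomial
segments, of arbitrary degree. As far as we know, no bound of smaller order
than the Davenport--Schinzel bound has been proved for either class in any degree.

\heading{A better bound for polynomials. }
Our main result answers Pettie's question in the negative, for both classes.

\begin{theorem}\label{t:main}
Let $t\ge2$ be fixed. The lower envelope of $n$ polynomials of degree at most
$2t+2$, or of $n$ polynomial segments of degree at most $2t+1$, has complexity
at most
\[
n\cdot 2^{O(\alpha(n)^{t-1}+\alpha(n)\log\alpha(n))}.
\]
Consequently, the complexity is $o(\lambda_s(n))$ for polynomials of every even
degree $s\ge6$, and $o(\lambda_{d+2}(n))$ for polynomial segments of every
degree $d\ge4$.
\end{theorem}

The second sentence follows by comparison with Theorem~\ref{t:ds}. For example,
sextics give $n\,\alpha(n)^{O(\alpha(n))}$, whereas
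$\lambda_6(n)=n\,2^{(1/2+o(1))\alpha(n)^2}$. For $t\ge3$ the exponent loses a
full factor of $\alpha(n)$. The proof occupies
Sections~\ref{s:contact}--\ref{s:ub}.

\heading{Moving points. }
Squared distances have even degree. Thus Theorem~\ref{t:main}, with $t=d-1$,
improves the bound $\lambda_{2d}(n)$ of Atallah \cite{Ata} in the following
problem.

\begin{corol}
Let $d\ge3$, and let $n$ points move in a Euclidean space, with coordinates
that are polynomials of degree at most $d$ in time. Then the point nearest to
the origin changes at most
$n\cdot2^{O(\alpha(n)^{d-2}+\alpha(n)\log\alpha(n))}$ times.
\end{corol}

\heading{Transitivity. }
Eli\'a\v{s} and Matou\v{s}ek \cite{EM} colored tuples of planar points by the
signs of their higher-order divided differences. By counting the sign changes
of the difference of two interpolating polynomials, they showed that this
coloring is transitive. This saved them one exponential over the bound from
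Ramsey's theorem.

Our argument has a similar shape, with Theorem~\ref{t:ds} in the place of Ramsey's
theorem. Let $r=2t$. Suppose that a curve $b$ has contact of order $r$ with $a$
in one interval and with $a'$ in another. We show that, under suitable side
conditions, $a$ and $a'$ then have contact of order at least $r-1$
(Lemma~\ref{l:trans}). The model case is
\[
b=0,\qquad a=(x-1)^r,\qquad a'=(x-2)^r.
\]
Here $a$ and $a'$ cross only once, so the phenomenon is invisible to
Davenport--Schinzel theory. We therefore measure contact by Descartes' rule of
signs, which also detects nearby complex roots.

A parity argument restores the lost unit of contact. Hence groups of curves
with pairwise high contact can be merged again and again. If the envelope is
too complex, the merging produces two curves whose contact exceeds what their
degree allows.

\heading{The work of Nivasch and Pettie. }
The closest earlier attempt to use geometry against Davenport--Schinzel
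sequences is that of Nivasch \cite{NivZ}. He showed that some Hart--Sharir
sequence cannot be realized by chords of a circle, though this did not give an
asymptotic improvement. Pettie \cite{Pet} suggested that his derivation trees
might help with realizability. The dyadic trees of Section~\ref{s:frames} are
of this kind, and nested pairs of curves play a role in his analysis as they do
in ours.

Several other ingredients are borrowed. The connection with path compression
goes back to Hart and Sharir \cite{HS}, and the connection with interval chains
to Nivasch \cite{Niv} and Geneson \cite{Gen}. Lemma~\ref{l:deep} uses Ackermann
levels in the manner of Tarjan \cite{Tar}. Passing to a fast-growing
subsequence in Lemma~\ref{l:trans} is a device used by Bukh and Matou\v{s}ek
\cite{BM}.

\heading{Open problems. }
\begin{enumerate}
\item We do not claim that Theorem~\ref{t:main} is tight. Can the power of
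$\alpha(n)$ in the exponent be made independent of the degree? The example at
the end of Section~\ref{s:contact} shows why our argument saves only one power.
\item For polynomials of odd degree $s\ge7$ defined on the whole line, our
theorem gives no improvement. Is the complexity $o(\lambda_s(n))$ there too?
\item Can the factor $\log\alpha(n)$ be removed for $t=2$?
\end{enumerate}

\section{On the definition of contact}\label{s:contact}

From now on, $r:=2t\ge4$ and $s:=r+2$, and all polynomials have degree at
most~$s$. We begin with some classical facts.

\heading{Descartes' rule on an interval. }
On an interval $J=[u,v]$ we use the coordinate $z=(x-u)/(v-x)$, which increases
from $0$ to $\infty$. For a polynomial $p$ we put
\[
p_J(z):=(1+z)^s\,p\Bigl(\frac{u+vz}{1+z}\Bigr)=\sum_{i=0}^s c_iz^i .
\]
Up to binomial factors, the $c_i$ are the Bernstein coefficients of $p$ on~$J$.
We have $c_0=p(u)$ and $c_s=p(v)$, and reflecting the $x$-axis reverses the
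sequence of coefficients.

Let $V(p,J)$ be the number of sign changes in $c_0,\ldots,c_s$, with zeros
skipped. We think of $V(a-b,J)$ as the order of contact of $a$ and $b$ in~$J$.
For the next lemma see, e.g., \cite[Chapters~2 and~10]{BPR}.

\begin{lemma}\label{l:desc}
\begin{enumerate}
\item[\rm(i)] $V(p,J)$ is even if $p(u)p(v)>0$, and odd if $p(u)p(v)<0$.
\item[\rm(ii)] If $I_1,I_2,\ldots$ are subintervals of $J$ with disjoint
interiors, then $V(p,J)\ge\sum_iV(p,I_i)$.
\item[\rm(iii)] Multiplying a polynomial in $z$ by $z+\gamma$, where
$\gamma>0$, does not increase the number of sign changes of its coefficients.
\end{enumerate}
\end{lemma}

In particular, $V(p,J)\ge1$ whenever $p$ takes both signs in~$J$.

We call $p$ \emph{clamped} on $J$ if it is positive at both endpoints of $J$
and, in addition, either $\deg p\le s-1$ or $p$ has a real root on each side
of~$J$.

\begin{lemma}\label{l:clamp}
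If $p$ is clamped on $J$, then $V(p,J)$ is even and at most $r$, and $p_J$ has
a root of absolute value at least~$1$.
\end{lemma}

\heading{Proof. }
If $\deg p\le s-1$, then $p_J(-1)=0$. A root $\xi>v$ of $p$ gives the root
$(\xi-u)/(v-\xi)<-1$ of $p_J$. In both cases $p_J=(z+\gamma)g$ with
$\gamma\ge1$ and $\deg g\le r+1$. So $V(p,J)\le r+1$ by
Lemma~\ref{l:desc}(iii), and $V(p,J)$ is even by Lemma~\ref{l:desc}(i).
\proofend

\heading{Dominant coefficients. }
Consider a polynomial $\sum c_iz^i$ and a number $w>0$. An index $i$ with
$c_i\ne0$ is \emph{falling at $w$} if $|c_i|w^i>|c_l|w^l$ for all $l>i$. It is
\emph{rising at $w$} if the same inequality holds for all $l<i$. A \emph{chain}
is a set of $r+1$ indices whose coefficients alternate in sign.

\begin{lemma}\label{l:chain}
There is a constant $K\ge3$ with the following property. Let $I\subseteq J$ and
$V(p,I)\ge r$. If $z\ge Kw$ on $I$, then $p_J$ has a chain of indices falling
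at~$w$. If $z\le w/K$ on $I$, then $p_J$ has a chain of indices rising at~$w$.
\end{lemma}

\heading{Proof. }
By reflection, it suffices to prove the first claim. Let $C:=4^s$ and
$K:=C^{(s+1)^2}$. The ratio of two nonzero terms $|c_i|z^i$ and $|c_l|z^l$ lies
in $[1/C,C]$ only for $z$ in an interval whose endpoints have ratio at
most~$C^2$. There are at most ${s+1\choose 2}$ pairs of terms. So at some
$z_0\in[w,Kw]$, every two nonzero terms differ by a factor larger than~$C$.

Let $y\in J$ be the point with coordinate $z_0$. Then $I\subseteq[y,v]$, and so
$V(p,[y,v])\ge r$. With $\lambda:=1+z_0$ we have
$p_{[y,v]}(z)=\lambda^{-s}p_J(z_0+\lambda z)$. Thus the $j$th coefficient of
$p_{[y,v]}$ is a positive multiple of
\[
\sum_{i\ge j}{i\choose j}c_iz_0^i .
\]
If not all terms of this sum vanish, let $i(j)\ge j$ maximize $|c_i|z_0^i$.
Since $C\ge2^{s+1}$, the sum has the sign of $c_{i(j)}$. The index $i(j)$ is
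nondecreasing in $j$. It is falling at $z_0$, and hence also at $w\le z_0$. So
the indices $i(j)$ contain the required chain.
\proofend

Now we can prove transitivity. It is essential that the intervals in the
following lemma are chosen before the polynomials.

\begin{lemma}[Transitivity lemma]\label{l:trans}
There is a constant $Q$ with the following property. Among any $Q$ disjoint
closed intervals we can choose two, $I_1$ and $I_2$, and an interval
$J\supseteq I_1\cup I_2$ whose endpoints are endpoints of the given intervals,
so that the following holds. If $p_1,p_2$ are clamped on $J$,
\[
V(p_1,I_1)\ge r,\qquad V(p_2,I_2)\ge r,
\]
and no coefficient of $(p_2-p_1)_J$ vanishes, then $V(p_2-p_1,J)\ge r-1$.
\end{lemma}

\heading{Proof. }
Color the triples $x<x'<x''$ of left endpoints according to whether
$x'\le(x+x'')/2$. In a homogeneous set, the distances from the smallest
element, or from the largest, at least double at each step. So for $Q$ large,
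Ramsey's theorem gives a monotone sequence $y_0,\ldots,y_4$ of left endpoints
with
\[
|y_{i+1}-y_0|\ge K^2|y_i-y_0|,\qquad i=1,2,3.
\]
Let $J$ have endpoints $y_0$ and $y_4$. Let $I_1$ be one of the given intervals
lying between $y_0$ and $y_1$, and $I_2$ one lying between $y_2$ and~$y_3$.
After a reflection we may assume $y_0<y_4$. With $w:=K\,z(y_1)$, we have
\[
z\le \frac wK\ \mbox{ on } I_1,\qquad\quad
Kw\le z\le\frac1{K^2-1}\le\frac1{2K}\ \mbox{ on } I_2 .
\]

Write $(p_1)_J=\sum e_iz^i$ and $(p_2)_J=\sum f_iz^i$. By
Lemmas~\ref{l:desc}(ii) and~\ref{l:clamp}, each of the two coefficient
sequences has exactly $r$ sign changes. Its nonzero terms thus form $r+1$ runs
of constant sign. Every chain takes one index from each run, and its signs are
$+,-,\ldots,-,+$. Lemma~\ref{l:chain} gives a chain $i_0<\cdots<i_r$ for $e$,
rising at $w$, and a chain $j_0<\cdots<j_r$ for $f$, falling at~$w$.

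The same lemma also gives a chain for $f$ that is rising at $1/2$. The index
$s$ cannot be rising at $1/2$. Otherwise we would have
$\sum_{l<s}|f_lz^l|<|f_sz^s|$ for all $|z|\ge1$, contrary to
Lemma~\ref{l:clamp}. So the last run of $f$ contains an index at most $s-1$.
Hence $j_{r-1}\le s-2=r$, and
\begin{equation}\label{e:j}
j_l\le l+1\qquad\mbox{for } 0\le l<r.
\end{equation}

Next, let
\[
E_i:=\max_{l\le i}|e_l|w^l,\qquad F_i:=\max_{l\ge i}|f_l|w^l .
\]
The first sequence is nondecreasing and the second nonincreasing. So there is
$\theta\in\{0,\ldots,s+1\}$ such that $F_i>E_i$ exactly for $i<\theta$. We
determine the sign of $f_i-e_i$ for two kinds of indices.
\begin{itemize}
\item If $i=j_l<\theta$, then $|f_i|w^i=F_i>E_i\ge|e_i|w^i$, and $f_i-e_i$ has
the sign of $f_i$. By (\ref{e:j}), there are at least $\min(\theta-1,r)$ such
indices.
\item If $i=i_l\ge\theta$, then $|e_i|w^i=E_i\ge F_i\ge|f_i|w^i$. Since
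$f_i\ne e_i$, the sign of $f_i-e_i$ is that of $-e_i$. There are at least
$r+1-\theta$ such indices.
\end{itemize}
Altogether we have at least $r$ indices. The signs at those of the first kind
alternate and begin with~$+$. The signs at those of the second kind alternate
and end with~$-$.

If only one kind occurs, we get at least $r-1$ sign changes. If both occur, we
get at least $r-2$, and their number is odd. Since $r$ is even, there are again
at least $r-1$.
\proofend

\heading{An example. }
The lemma concerns the highest order of contact that a clamped polynomial can
have, and the proof does not extend to lower orders. For $s=8$, put
$y=z/\gamma$ and
\[
(p_1)_J=(1+z)^2(1+y)^2(y-1/\rho)^4,\qquad
(p_2)_J=(1+z)^2(1+y)^2(1-y/\rho)^4 .
\]
Both polynomials are clamped. They have fourfold roots at $z=\gamma/\rho$ and
$z=\gamma\rho$, respectively. For large $\rho$ and small $\gamma$, these roots
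are placed like $I_1$ and $I_2$ above. However, as $\rho\to\infty$, the
difference divided by $(1+z)^2$ tends to $1+2y+y^2-y^4-2y^5-y^6$. So
$V(p_2-p_1,J)=1$ for large~$\rho$.

\section{Symbols and their frames}\label{s:frames}

Let $A_0(x):=x+1$, and let $A_{i+1}(x)$ be the result of applying $A_i$ to $x$
a total of $x$ times. We take $\alpha(m)$ to be the least $k$ with $A_k(2)>m$.
The usual definitions differ from this one by at most an additive constant.
We write $[m]:=\{1,\ldots,m\}$.

We need two known results. The first is the upper bound for stabbing interval
chains with $r$-tuples, in the range where the number of tuples is linear.

\begin{theorem}[Alon, Kaplan, Nivasch, Sharir, and Smorodinsky \cite{AKNSS}]
\label{t:stab}
Let $r\ge4$ be a fixed even integer, and let $k\ge\alpha(m)$. There are a number
$P=2^{O(k^{r/2-1})}$ and a set of $O(m)$ increasing $r$-tuples in $[m]$ with the
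following property. For all $a_0<a_1<\cdots<a_P$ in $[m]$, one of the tuples
has its entries in $r$ different intervals $(a_{i-1},a_i]$.
\end{theorem}

\begin{theorem}[Chazelle \cite{Cha}; see also Thorup \cite{Tho}]\label{t:short}
In every rooted forest with $M$ nodes one can choose $O(M)$ \emph{shortcuts},
each leading from a node to one of its ancestors, so that every node can reach
each of its ancestors by $O(\alpha(M))$ consecutive shortcuts.
\end{theorem}

\heading{Blocks and symbols. }
Fix curves as in Theorem~\ref{t:main} and \emph{sample points}
$x_1<\cdots<x_N$ witnessing the complexity of their envelope. We use the same
letter for a curve and for its polynomial. Adding small generic constants to
the curves preserves visibility at the sample points. So we may assume that no
coefficient of $(a-b)_J$ vanishes whenever $a,b$ are different curves and the
endpoints of $J$ are sample points.

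Suppose that the sample points are divided into consecutive \emph{blocks},
numbered $1,\ldots,m$. Here $m$ is a power of $2$, and empty blocks are allowed.
For an interval $D\subseteq[m]$, let $\langle D\rangle$ be the convex hull of
the sample points in its blocks.

A curve \emph{appears} in a block if it is visible at one of its points. For
each curve, we list the blocks in which it appears and cut the list into
consecutive runs of length $\mu$, discarding a shorter remainder. Each run is
called a \emph{symbol}, and the symbol \emph{appears} in the blocks of the run.
Of two symbols of the same curve, one entirely precedes the other. In
expressions such as $a-b$, a symbol stands for its polynomial.

\begin{prop}\label{p:symbols}
Let $k\ge\max(\alpha(m),2)$. There are numbers
$\mu=2^{O(k^{t-1}+k\log k)}$ and $\kappa=k^{O(1)}$, depending only on $t$ and
$k$, such that there are at most $\kappa m$ symbols.
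\end{prop}

The proof is completed in Section~\ref{s:ub}. We use the following parameters.
\begin{itemize}
\item $P$ is as in Theorem~\ref{t:stab}, and $M=O(m)$ is the number of tuples
in that theorem.
\item $H=O(k)$ bounds the number of consecutive shortcuts needed in
Theorem~\ref{t:short} for forests with at most $2M$ nodes.
\item $Q=2^q$ is a constant large enough for Lemma~\ref{l:trans}.
\item $L:=(k+1)^{s+3}$, $\ h:=q+2H+6$, and $\mu:=(L+2)^hP$.
\end{itemize}

Visibility enters through two observations. First, suppose that two different
curves both appear in an interval $D$ of blocks and are defined throughout
$\langle D\rangle$. Then their difference takes both signs in
$\langle D\rangle$. The second observation is the next lemma.

\begin{lemma}\label{l:nest}
Let $a,b$ be different curves and let $D$ be an interval of blocks. Suppose
that $a$ appears on both sides of $D$, and that $b$ is visible at points $u<v$
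of $\langle D\rangle$. Then $a-b$ is clamped on $[u,v]$.
\end{lemma}

\heading{Proof. }
The curve $a$ is defined throughout $\langle D\rangle$, so $a-b$ is positive at
$u$ and~$v$. For segments, $\deg(a-b)\le s-1$. For polynomials on the whole
line, $a-b$ is negative wherever $a$ is visible, so it has a root on each side
of $[u,v]$.
\proofend

\heading{Deep symbols. }
A \emph{dyadic interval} of \emph{level} $\ell$ is a set of the form
$\{(i-1)2^\ell+1,\ldots,i2^\ell\}$. Any two dyadic intervals are nested or
disjoint. A dyadic interval is \emph{branching} for a symbol if the symbol
appears in both of its halves. A symbol is \emph{deep} if it has more than $L$
nested branching intervals.

\begin{lemma}\label{l:deep}
There are $O(k^{s+3}m)$ deep symbols.
\end{lemma}

\heading{Proof. }
Put $j:=s+3$. We build an ordered tree of height $k$ whose nodes are ranges of
integers. The root is $[2,A_k(2))$. A node $[x,A_{i+1}(x))$ has $x$ children,
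obtained by cutting it at $A_i(x),A_i(A_i(x)),\ldots$\,. The leaves are single
integers, and a node containing $\ell$ has at most $\ell$ children.

Consider a deep symbol $a$. Let $D_0\subset D_1\subset\cdots$ be the dyadic
intervals, indexed by level, that contain a fixed block from the smallest of
its nested branching intervals. Let $X$ be the set of levels $\ell\ge2$ of
these branching intervals. Then $|X|\ge L$, the set $X$ lies in the root range,
and $a$ appears in $D_\ell\setminus D_{\ell-1}$ for every $\ell\in X$.

For $\ell\in X$, consider the $k$ non-root nodes on the path to the leaf
$\ell$. For each of them, record how many of its later siblings meet~$X$. The
resulting vector determines $\ell$, and at most $(k+1)^{j-1}<L$ vectors have
sum less than~$j$. Hence for some $\ell\in X$ there are $j$ disjoint nodes
$[y,y')$ with $y>\ell$, each meeting $X$ and each a child of an ancestor
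of~$\ell$.

For each of these nodes, $a$ appears in $D_{y'-1}\setminus D_{y-1}$. This set
has a left part and a right part, and we choose one in which $a$ appears. We
label $a$ by the resulting $j$ disjoint intervals. A label is determined by
$D_\ell$, the $j$ nodes, and the $j$ sides. So the number of labels is at most
\[
\sum_{\ell\ge2}\frac m{2^\ell}\,(2k\ell)^j=O(k^jm).
\]

Two symbols with the same label interleave, so they belong to different curves.
Both curves are defined throughout the $j-2=s+1$ inner intervals of the label,
and their difference takes both signs in each. This is impossible in degree at
most $s$, so all labels are distinct.
\proofend

\heading{Frames. }
Fix a symbol. A dyadic interval is \emph{heavy} if the symbol appears in more
than $P$ of its blocks. For dyadic intervals $D'\subset D$, we write
$D'\Subset D$ if the symbol appears in $D$ on both sides of~$D'$.

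A \emph{frame} of the symbol consists of dyadic intervals
\[
R\Subset R^+\Subset[m],
\]
of disjoint dyadic intervals $Y_1,\ldots,Y_Q\subseteq R$, and, for each
$\tau\in[Q]$, of dyadic intervals
\[
Z_{\tau,H}\Subset\cdots\Subset Z_{\tau,1}\Subset Z_{\tau,0}\Subset Y_\tau
\]
with $Z_{\tau,H}$ heavy.

\begin{lemma}\label{l:frame}
Every symbol that is not deep has a frame.
\end{lemma}

\heading{Proof. }
Say that a dyadic interval has \emph{rank at least $0$} if it is heavy. It has
\emph{rank at least $i+1$} if it contains a dyadic interval both of whose
halves have rank at least~$i$.

An interval $D$ of rank at least $i+2$ contains some $D'\Subset D$ of rank at
least $i$: apply the definition twice, passing first to the left half and then
to the right half. An interval of rank at least $i+q$ contains $Q$ disjoint
intervals of rank at least~$i$. So it suffices to show that $[m]$ has rank at
least $4+q+2(H+1)=h$.

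Call an inclusion-minimal heavy interval an \emph{atom}. We claim that if $D$
has rank less than $i$, where $i\ge1$, and contains at most $l$ nested branching
intervals, then it contains at most $(l+1)^{i-1}$ atoms. We use induction on the
length of~$D$. The claim is clear if $D$ is an atom or contains none, and if all
its atoms lie in one half we pass to that half. Otherwise $D$ is branching,
$i\ge2$, and one half has rank less than $i-1$. The number of atoms is then at
most $l^{i-2}+l^{i-1}\le(l+1)^{i-1}$.

An atom contains at most $2P$ appearances of the symbol. Every appearance
outside the atoms lies in a non-heavy half of a branching interval that
contains an atom. Each atom lies in at most $L$ branching intervals. So the
number of appearances is at most $(L+2)P$ times the number of atoms. If $[m]$
had rank less than $h$, this would be at most $(L+2)P(L+1)^{h-1}<\mu$, a
contradiction.
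\proofend

\section{An upper bound on the number of symbols}\label{s:ub}

Here we prove Proposition~\ref{p:symbols} and Theorem~\ref{t:main}. We discard
the deep symbols and fix a frame for every remaining symbol $a$. Its parts are
denoted by $R(a)$, $Z_{\tau,i}(a)$, and so on. An \emph{item} is a pair
$(a,\tau)$ with $\tau\in[Q]$.

\heading{The construction. }
We maintain a partition of the items into \emph{clusters}, which may be empty.
Each cluster $C$ has a dyadic interval $W_C$, called its \emph{window}.
\begin{enumerate}
\item There is one initial cluster for each of the $M$ tuples of
Theorem~\ref{t:stab}. Its window is the smallest dyadic interval containing the
tuple. For an item $(a,\tau)$, we choose $P+1$ blocks of $Z_{\tau,H}(a)$ in
which $a$ appears, and we put the item in the cluster of a tuple that the
theorem provides for these blocks. The window of this cluster lies in
$Z_{\tau,H}(a)$.

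\item We process the symbols $b$ one at a time, in order of nondecreasing
length of~$R(b)$. Let $C_\tau$ be the current cluster of $(b,\tau)$. If
$W_{C_\tau}\not\subseteq Z_{\tau,0}(b)$ for some $\tau$, we call $b$
\emph{stuck}, delete its items, and go on to the next symbol.

\item If $b$ is not stuck, we choose, for each $\tau$, sample points
$u_\tau<v_\tau$ at which $b$ is visible, lying in blocks of $Y_\tau(b)$ on
opposite sides of $Z_{\tau,0}(b)$. The $Q$ intervals $[u_\tau,v_\tau]$ are
disjoint. Lemma~\ref{l:trans} selects two of them, with indices $\tau_1$ and
$\tau_2$, and an interval~$J$. We delete the items of $b$, and we \emph{merge}
$C_{\tau_1}$ and $C_{\tau_2}$ into a new cluster with window $R(b)$.
\end{enumerate}

The two merged clusters are different, since their windows are disjoint. Each
merge thus reduces the number of clusters by one, and at most $M$ symbols are
not stuck. All clusters ever created form a forest with at most $2M$ nodes, in
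which a new cluster is the parent of the two that were merged. Windows grow
from child to parent.

The next lemma is where transitivity is used.

\begin{lemma}\label{l:inv}
At all times, every current cluster $C$ has the following properties.
\begin{enumerate}
\item[\rm(a)] For every item $(a,\tau)\in C$, we have $W_C\subseteq R(a)$.
\item[\rm(b)] Any two different items $(a,\tau),(a',\tau')\in C$ belong to
different curves, and
\[
V(a-a',\langle W_C\rangle)\ge r-1 .
\]
\end{enumerate}
\end{lemma}

\heading{Proof. }
First let $C$ be the initial cluster of a tuple $c_1<\cdots<c_r$. Property (a)
is clear. Each symbol with an item in $C$ appears before block $c_1$, in or
after block $c_r$, and in each of the $r-1$ intervals $[c_l,c_{l+1})$.

Two items of one symbol cannot both lie in $C$, since their intervals
$Z_{\tau,H}$ are disjoint. Neither can items of two symbols of one curve, since
such symbols do not interleave. For two different curves, the difference takes
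both signs in each of the $r-1$ intervals. So (b) follows from
Lemma~\ref{l:desc}.

Deleting items does no harm, so it remains to consider a merge made for a
symbol~$b$. Let $a$ be an unprocessed symbol other than $b$ with an item in
$C_{\tau_i}$, where $i\in\{1,2\}$. The dyadic intervals $R(a)$ and $R(b)$ both
contain $W_{C_{\tau_i}}$, and $R(a)$ is at least as long as $R(b)$. Hence
$R(b)\subseteq R(a)$, which proves~(a).

It follows that $a$ appears on both sides of $R(b)$. By (b) for the old cluster,
$a$ and $b$ belong to different curves. So by Lemma~\ref{l:nest}, $a-b$ is
clamped both on $J$ and on $I_i:=[u_{\tau_i},v_{\tau_i}]$. Since $I_i$ contains
$\langle W_{C_{\tau_i}}\rangle$, we have $V(a-b,I_i)\ge r-1$. This number is even
by Lemma~\ref{l:clamp}, and therefore
\[
V(a-b,I_i)\ge r .
\]

Now let $a_1$ and $a_2$ have items in $C_{\tau_1}$ and $C_{\tau_2}$,
respectively. If they belonged to the same curve, we would have
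$V(a_1-b,J)\ge2r$, contradicting Lemma~\ref{l:clamp}. So we can apply
Lemma~\ref{l:trans} to $p_i:=a_i-b$, and we get $V(a_2-a_1,J)\ge r-1$. Since
$J\subseteq\langle R(b)\rangle$, property (b) holds for this pair. For two items
from the same old cluster, it persists because the window has only grown.
\proofend

\begin{lemma}\label{l:stuck}
There are $O(m)$ stuck symbols.
\end{lemma}

\heading{Proof. }
Apply Theorem~\ref{t:short} to the completed forest of clusters. We will assign
a different shortcut to each stuck symbol.

Let $b$ be stuck because of the item $(b,\tau)$, and write
$Z_i:=Z_{\tau,i}(b)$. From the initial cluster of this item we can reach its
last cluster by at most $H$ shortcuts. Let
$W_0\subseteq W_1\subseteq\cdots\subseteq W_l$, with $l\le H$, be the windows of
the clusters visited. We have $W_0\subseteq Z_H$. Thus all the $W_g$ and $Z_i$
are dyadic intervals containing $W_0$, and they are totally ordered by
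inclusion. Since $b$ is stuck, $W_l\supseteq Z_0$.

There are $H$ pairs $Z_{i+1}\subset Z_i$ and fewer than $H$ intermediate
windows. So for some $i$, no $W_g$ lies strictly between $Z_{i+1}$ and~$Z_i$.
Consequently, one of the shortcuts used, say from $C$ to $C'$, satisfies
\[
W_C\subseteq Z_{i+1}\Subset Z_i\subseteq W_{C'} .
\]
We assign this shortcut to~$b$. Note that $b$ had an item in $C$ when $C$ was
created, and that $b$ appears in $W_{C'}$ on both sides of $W_C$. Moreover,
$W_{C'}\subseteq R(b)$ by Lemma~\ref{l:inv}(a).

Suppose that two symbols $a$ and $b$ receive the same shortcut, from $C$
to~$C'$. By Lemma~\ref{l:inv}(b), their curves are different and
$V(a-b,\langle W_C\rangle)\ge r-1$. Both curves are defined throughout
$\langle W_{C'}\rangle$. Their difference takes both signs in the left part of
$W_{C'}\setminus W_C$, and also in the right part. By Lemma~\ref{l:desc},
\begin{equation}\label{e:many}
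V(a-b,\langle W_{C'}\rangle)\ge r+1 .
\end{equation}

On the other hand, $R^+(a)$ and $R^+(b)$ both contain $W_{C'}$, so they are
nested, say $R^+(b)\subseteq R^+(a)$. Choose points $u<v$ at which $b$ is
visible, in blocks of $R^+(b)$ on opposite sides of $R(b)$. Then $[u,v]$
contains $\langle W_{C'}\rangle$. The symbol $a$ appears on both sides of
$R^+(b)$, so $a-b$ is clamped on $[u,v]$ by Lemma~\ref{l:nest}. Hence
$V(a-b,[u,v])\le r$ by Lemma~\ref{l:clamp}, contradicting~(\ref{e:many}).
\proofend

There are thus $O(k^{s+3}m)$ deep symbols, $O(m)$ stuck ones, and at most
$M=O(m)$ others. Also,
\[
\mu=(L+2)^hP=2^{O(k\log k+k^{t-1})}.
\]
This proves Proposition~\ref{p:symbols}.

\heading{Finishing the proof of Theorem~\ref{t:main}. }
The sequence of curves visible at $x_1,\ldots,x_N$ is a Davenport--Schinzel
sequence of order at most $s+1$. So each ordered pair of curves occurs at
consecutive positions at most $(s+2)/2$ times. It follows that a contiguous
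part of the sequence that uses $\nu$ curves has length at most $s\nu^2$. In
particular, $N\le sn^2$.

Let $k:=\alpha(2sn^2)=\alpha(n)+O(1)$, and take integers $\mu$ and
$\kappa\ge1$ as in Proposition~\ref{p:symbols}. Divide the sample points into
$m_0$ blocks of exactly
\[
B:=s(3\mu\kappa)^2
\]
points each, discarding fewer than $B$ points. We may assume $m_0\ge1$. Add
empty blocks so that the total number $m$ of blocks is a power of $2$ with
$m<2m_0$.

We count the pairs consisting of a curve and a block in which it appears. At
least $3\mu\kappa$ curves appear in each of the $m_0$ full blocks. On the other
hand, every pair belongs either to one of at most $2\kappa m_0$ symbols or to
one of at most $n$ discarded remainders. Hence
\[
3\mu\kappa m_0\le\mu(2\kappa m_0+n),
\]
and so $m_0\le n$. We conclude that
\[
N\le(n+1)B=n\cdot2^{O(\alpha(n)^{t-1}+\alpha(n)\log\alpha(n))}.
\]
\proofend

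\end{document}
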